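\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{times,microtype,amsmath,amsthm,amssymb,xspace}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\IP}{\mathrm{IP}}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\reach}{\textsc{reach}\xspace}
\newcommand{\msr}{\textsc{msreach}\xspace}
\newcommand{\topo}{\textsc{topo}\xspace}
\newcommand{\acyc}{\textsc{acyc}\xspace}
\newcommand{\sconn}{\textsc{str-conn}\xspace}
\newcommand{\scc}{\textsc{scc}\xspace}
\newcommand{\scctopo}{\textsc{scc-topo}\xspace}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
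\newtheorem{fact}[theorem]{Fact}

\title{Semi-Streaming Digraph Problems:\\ $n^{0.208}$ Passes Suffice and Polynomially Many Are Needed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many passes a semi-streaming algorithm needs for topological sorting, strongly connected components (SCCs), and reachability in an $n$-node digraph. Ghosh and Janfaza gave $n^{1/2+o(1)}$-pass algorithms for the first two problems, and Hoppenworth, Li, Mahabadi, and Tarnawski obtained $n^{1/3+o(1)}$ passes for all three. The best lower bound has been $\Omega(\log n/\log\log n)$.

We improve both sides. First, for every fixed $\eps>0$, the three problems can be solved in $O(n^{(\sqrt2-1)/2+\eps})$ passes, and so in $O(n^{0.208})$ passes. This is below the $n^{1/4}$ barrier for linear-size shortcut sets. Second, the exponent cannot be brought to zero: for every $\eps>0$ there is a $\delta>0$ such that every randomized algorithm with $n^{2-\eps}$ bits of space needs $n^{\delta}$ passes. The lower bound also holds for bipartite perfect matching and undirected shortest paths. Thus the semi-streaming pass complexity of these problems is $n^{\Theta(1)}$. The exact exponent remains open.
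\end{abstract}

\section{Introduction}

A semi-streaming algorithm \cite{FKMSZ} reads the edges of an $n$-node graph in one or more passes, using $\tO(n)=O(n\polylog n)$ bits of memory. One pass decides whether an undirected graph is connected. For the directed counterparts of this problem, it has been unknown whether the right number of passes is polylogarithmic or polynomial.

\paragraph{Motivation and Background.}
Guruswami and Onak \cite{GO} showed that directed $s,t$-reachability needs $\Omega(\log n/\log\log n)$ semi-streaming passes. Assadi and Raz \cite{AR} proved an $n^{2-o(1)}$ space bound for two passes, and Chen et al.\ \cite{CKPSSY} extended it to $o(\sqrt{\log n})$ passes. Such bounds transfer to acyclicity testing and topological sorting \cite{CGMV}.

On the algorithmic side, the shortcut sets of Jambulapati, Liu, and Sidford \cite{JLS} give reachability in $n^{1/2+o(1)}$ passes \cite{AJJST}. The main theorem of Ghosh and Janfaza \cite{GJ} attains this bound for topological sorting, and they do the same for SCC decomposition. Hoppenworth, Li, Mahabadi, and Tarnawski \cite{HLMT} reached $n^{1/3+o(1)}$ passes for reachability and shortest paths. Through a reduction of Schudy \cite{Schudy}, their bound also covers topological sorting and SCCs. To our knowledge it is the best previous bound for each of these problems.

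\paragraph{Our Contributions with Comparison to Prior Work.}
We lower the exponent from $1/2$ in \cite{GJ} and $1/3$ in \cite{HLMT} to any constant above $(\sqrt2-1)/2=0.2071\ldots$. Breadth-first search with $O(n)$ shortcut edges cannot achieve this, since some graphs keep diameter $\widetilde\Omega(n^{1/4})$ whichever shortcuts are added \cite{BH}.

One would then hope for $\polylog n$ passes, or at least $n^{o(1)}$. We prove that this is impossible, even with nearly quadratic space. As far as we know, this is the first superlogarithmic pass lower bound for semi-streaming reachability. It removes the exponential gap between the bounds that is highlighted in \cite{GJ,HLMT}.

\subsection{Our Results}

\begin{theorem}\label{thm:upper}
For every fixed $\eps>0$, there is a randomized semi-streaming algorithm that topologically sorts a DAG in $O(n^{(\sqrt2-1)/2+\eps})$ passes, with high probability. On a general digraph, the same bound holds for listing the SCCs in topological order, for multi-source reachability, and for testing acyclicity or strong connectivity.
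\end{theorem}

The polylogarithmic factor in the space depends on $\eps$. Our second theorem is unconditional.

\begin{theorem}\label{thm:lower}
For every $\eps\in(0,1]$ there is a $\delta=\Omega(\eps^4/\log(2/\eps))$ such that the following holds for all large $n$. Every randomized streaming algorithm that decides $s,t$-reachability on $n$-node DAGs with probability at least $2/3$, using at most $n^{2-\eps}$ bits, makes at least $n^{\delta}$ passes.
\end{theorem}

\begin{corollary}\label{cor:all}
The bound of Theorem~\ref{thm:lower} also holds for topological sorting, acyclicity testing, strong connectivity, SCC decomposition, exact $s,t$-distance in unweighted undirected graphs, and deciding whether a bipartite graph has a perfect matching.
\end{corollary}

\subsection{Other Related Work}

Polynomial pass lower bounds were known for some other problems, such as lexicographically-first maximal independent set \cite{ACK} and degeneracy \cite{AGLMM}. Reachability has a two-party protocol with only $O(n\log n)$ bits, so a two-party lower bound for it must exploit the number of rounds. Bernstein et al.\ \cite{BFHHS} recently proved polynomial diameter lower bounds for shortcut sets with Steiner vertices. Their result limits the shortcut method, whereas Theorem~\ref{thm:lower} applies to every streaming algorithm.

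\subsection{Technical Overview}

\paragraph{Reachability in an Ordered DAG.}
Suppose that a topological order is known. We consider a sequence of $k$ reachability queries in a graph with $n/\sigma$ vertices, each having at most $N$ ancestors and descendants. We alternate between two reductions.

The first divides $N$ by $g^2$ and multiplies the number of queries by $g$. It is the pivot partition of \cite{Fineman,JLS}, stopped early as in \cite{ABPS} and in the implicit shortcut sets of \cite{HLMT}.

The second is the main new step. It spends the spare factor $\sigma$ of memory on random pivots. For each query, the pivots give an inner and an outer approximation of the answer, and between the two the parameter $N$ is effectively $N/\sigma$. This resembles the fingerprint argument for graph containers \cite{KW}. The outer approximations only grow, so we can maintain them in blocks by the logarithmic method \cite{BS}. Large blocks are rebuilt rarely, and small blocks have still more spare memory. The two recurrences improve an exponent $\alpha\le1/2$ whenever $(1-2\alpha)^2<8\alpha^2$.

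\paragraph{Topological Sorting and SCC Decomposition.}
We start from an arbitrary order and give forward edges length $0$ and backward edges length $1$. The ordered-DAG algorithm computes balls of small radius. A directed low-diameter decomposition, in the style of \cite{BNW,ABC}, then halves the expected number of backward edges.

\paragraph{The Lower Bound.}
Our hard problem is recursive. One must solve a family of subproblems to learn an index, and the index says which family to solve next. Each level therefore multiplies the number of rounds by a constant larger than one. Hidden indices of this kind appear in \cite{ACK,AR,CKPSSY}, and hard subinstances are recursively overlaid in \cite{AKNS}. We recurse in both places. We prove the tradeoff for decision trees and transfer it to protocols by a lifting theorem \cite{CFKMP}.

To have $\Omega(\log n)$ levels, each level may enlarge the graph only by a constant factor. We achieve this by drawing all levels in one lattice of constant dimension, with different families moving at different velocities. Strict convexity keeps the unselected families from creating false paths. This use of convexity is familiar from \cite{Hesse,AMS}. Here a single Lipschitz function enforces it at all scales at once.

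\subsection{Organization}

Section~\ref{sec:prelims} fixes notation and tools. Section~\ref{sec:alg} proves Theorem~\ref{thm:upper}. Section~\ref{sec:lb}, which is independent of it, proves Theorem~\ref{thm:lower}. Section~\ref{sec:cons} proves Corollary~\ref{cor:all} and states what remains open.

\section{Preliminaries}\label{sec:prelims}

\subsection{Notation, Terminology, and Model}

\paragraph{Notation and terminology.}
We write $u\leadsto v$ if there is a directed path from $u$ to $v$, possibly of length zero. In that case $u$ and $v$ are \emph{related}. The sets of ancestors and descendants of $v$ in a graph $H$ are $A_H(v)$ and $D_H(v)$. Both contain $v$. We extend this notation to vertex sets by taking unions, and we drop $H$ when it is clear.

A set $X$ is \emph{up-closed} if $A(X)=X$ and \emph{down-closed} if $D(X)=X$. It is \emph{convex} if it contains every path whose two ends it contains. Up-closed sets, down-closed sets, and intersections of convex sets are convex. A \emph{cell graph} of $H$ is a union of induced subgraphs on pairwise disjoint convex sets, called \emph{cells}. A cell graph of a cell graph of $H$ is again a cell graph of $H$.

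We write $F\lesssim F'$ for $F\le n^{o(1)}F'$, uniformly in all parameters that are not fixed constants. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$ for an arbitrarily large constant $c$.

\paragraph{The streaming model.}
The vertex set is known in advance. Each pass presents every edge once, in an adversarial order. Only space and passes are counted. Our auxiliary graphs arise from the input by contracting, reversing, copying, and deleting according to stored vertex labels. Hence one pass over the input gives one pass over any of them. Parallel edges created by contraction will not matter. An \emph{ordered DAG} is a streamed DAG with a topological order held in memory.

\subsection{Problems}

We follow the shorthand of \cite{GJ}.
\begin{description}
\item \reach, \msr: Decide whether $s\leadsto t$; output $D(S)$ for a given set $S$.
\item \topo: Output a topological order of a DAG.
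\item \acyc, \sconn: Decide whether the graph is acyclic; decide whether it is strongly connected.
\item \scc, \scctopo: Output the SCCs; output them in topological order.
\end{description}

\subsection{Basic Tools and Facts}

We use Chernoff bounds without further comment. A \emph{parallel decision tree} works in rounds. In each round it queries a set of input bits, chosen from the answers of earlier rounds. Let $\IP(x,y)=\sum_{i=1}^b x_iy_i \bmod 2$. This function has discrepancy at most $2^{-b/2}$, so the following is a special case of \cite[Theorem 5.1]{CFKMP}.

\begin{fact}[Round-preserving lifting]\label{fact:lift}
There is an absolute constant $c_0$ with the following property. Let $\ell\ge2$ and $b\ge c_0\log\ell$. Consider a public-coin protocol with $r$ rounds and $C$ bits of communication on inputs $\bx,\by\in(\{0,1\}^b)^\ell$. There is a randomized parallel decision tree with at most $r$ rounds and $O(C/b+1)$ queries that outputs a transcript. For every $z\in\{0,1\}^\ell$, its output on $z$ is within total variation distance $2^{-\Omega(b)}$ of the protocol's transcript on a uniform pair $(\bx,\by)$ satisfying $\IP(\bx_i,\by_i)=z_i$ for all $i$.
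\end{fact}

The cited statement assumes $C\le 2b\ell$. For larger $C$ the tree can read all of $z$ in one round.

\begin{fact}[McShane \cite{McShane}]\label{fact:ext}
A real-valued $1$-Lipschitz function on a subset of a metric space has a $1$-Lipschitz extension to the whole space.
\end{fact}

\section{Algorithms for Topological Sort and SCC Decomposition}\label{sec:alg}

Most of this section proves the following special case of Theorem~\ref{thm:upper}.

\begin{proposition}\label{prop:ordered}
For every fixed $\alpha_0>(\sqrt2-1)/2$, \msr on ordered DAGs can be solved w.h.p.\ in $n^{\alpha_0+o(1)}$ semi-streaming passes.
\end{proposition}

\subsection{Sessions and Searches}

A DAG is \emph{$N$-thin} if each vertex has at most $N$ ancestors and at most $N$ descendants. It is \emph{$N$-light} if, in each of its subgraphs $H'$, at least half of the vertices satisfy $\min(|A_{H'}(v)|,|D_{H'}(v)|)\le N$. Thin graphs are light. Both properties are preserved by subgraphs, reversal, and disjoint unions. For $N<1$, only the empty graph has either property.

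Let $\sigma,k\ge1$ and $0<N\le n$ be real. A \emph{$(\sigma,N,k)$-session} is given an $N$-light ordered DAG $H$ with at most $n/\sigma$ vertices. It then receives at most $k$ queries $S_1\subseteq S_2\subseteq\cdots$, and must return $D_H(S_i)$ before it sees $S_{i+1}$. It may use $\tO(n)$ space, whatever the value of $\sigma$. It must be correct w.h.p.\ on each fixed sequence of queries. We write $P(\sigma,N,k)$ for its total number of passes, and $Q(\sigma,N,k)$ for this number when $H$ is promised to be $N$-thin.

An inequality between these quantities stands for a reduction: algorithms for the right side give an algorithm for the left side. Each reduction loses at most a polylogarithmic factor in space and makes polynomially many calls. We nest them only to constant depth. A caller may choose its queries adaptively. Indeed, correct answers are unique, so until the first error the queries are those of an ideal execution that does not depend on the session's coins. An execution that exceeds its space or pass bound is aborted.

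Two reductions are immediate:
\begin{align}
P(\sigma,N,yk)&\le O(y)\cdot P(\sigma,N,k) &&(y\ge1),\label{eq:restart}\\
P(1,N,1)&\le O(\sigma)\cdot\bigl(1+P(\sigma,N,1)\bigr) &&(1\le\sigma\le n).\label{eq:window}
\end{align}
For \eqref{eq:restart}, which also holds for $Q$, restart after every $\lfloor k\rfloor$ queries. For \eqref{eq:window}, cut the order into $O(\sigma)$ intervals and solve them from left to right. Before each interval, one pass finds its vertices that have a reached in-neighbor.

A \emph{search} in $H$ computes $D_H(S)$ or $A_H(S)$ for one set $S$. The next lemma combines group testing with size estimation in the manner of Cohen \cite{Cohen}.

\begin{lemma}\label{lem:list}
Let $H$ be a DAG with $m\le n$ vertices. The following hold w.h.p., as do their versions for descendants.
\begin{enumerate}
\item[(i)] Let $Z$ be a vertex set and $\Delta\ge1$ an integer. With $O(\Delta\log n)$ non-adaptive searches and $\tO(m\Delta)$ space, we can find all $v$ with $|A(v)\cap Z|\le\Delta$, together with their sets $A(v)\cap Z$.
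\item[(ii)] Let $M>0$. With $O(\log^2n)$ searches and $\tO(m)$ space, we can find an up-closed set that contains every $v$ with $|A(v)|\le M$ and no $v$ with $|A(v)|>2M$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compute $D(Y)$ for $O(\Delta\log n)$ random sets $Y$, each containing every element of $Z$ independently with probability $1/(2\Delta)$. Put $z\in Z$ on the list of $v$ if $v\in D(Y)$ for every tested $Y\ni z$. The list always contains $A(v)\cap Z$. Suppose that $|A(v)\cap Z|\le\Delta$ and $z\notin A(v)$. Each test contains $z$ and avoids $A(v)$ with probability at least $1/(4\Delta)$, so w.h.p.\ $z$ is not listed. It therefore suffices to keep the lists of size at most $\Delta$.

For (ii), output the empty set if $M<1$. Otherwise sample $Z$ at rate $\rho=\min(1,c\log n/M)$ for a large constant $c$, and use (i) to output $\{v:|A(v)\cap Z|\le 3\rho M/2\}$.
\end{proof}

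\subsection{Trading Queries for Thinness}

An \emph{$(M,\beta)$-scaffold} of $H$ consists of $\tO(n)$ \emph{shortcuts}, which are pairs $(u,v)$ with $u\leadsto v$, and $\polylog n$ many $M$-thin cell graphs $H_1,H_2,\ldots$ of $H$. Whenever $u\leadsto v$, it must be possible to go from $u$ to $v$ in at most $\beta$ \emph{moves}. A move follows one edge of $H$, one shortcut, or any path inside one $H_i$.

This is a variant of the implicit shortcut sets of \cite{HLMT}. The analysis of Phase~2 below follows \cite{JLS}. We give it in full because we need bounds in terms of $N$ for light graphs.

\begin{lemma}\label{lem:scaffold}
Let $H$ be an $N$-light DAG with at most $n$ vertices, where $1\le N\le n$, and let $g\ge1$. An $(N/g^2,\,gn^{o(1)})$-scaffold of $H$ can be built w.h.p.\ with $\tO(n)$ space and $\polylog n$ searches in cell graphs of $H$.
\end{lemma}

\begin{proof}
Put $M=N/g^2$.

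\emph{Phase 1: Peeling.} Apply Lemma~\ref{lem:list}(ii) with parameter $N$ in both directions, obtaining an up-closed set $X$ and a down-closed set $Y$. Make $X$ and $Y\setminus X$ cells. The remaining set is convex, and by lightness it has at most half of the vertices. Repeat inside it. This gives $O(\log n)$ cells. In each, either all ancestor sets or all descendant sets have size at most $2N$.

Consider a cell of the first kind; the second is symmetric. In each of its subgraphs the average number of descendants is at most $2N$, so half of the vertices have at most $4N$. Thus $O(\log n)$ further peeling steps, with parameter $4N$, split the cell into $8N$-thin cells. We obtain a spanning $8N$-thin cell graph $J_0$ with $O(\log^2n)$ cells. By convexity, each path of $H$ consists of $O(\log^2n)$ paths of $J_0$ joined by single edges.

\emph{Phase 2: Recursive partitioning.} Let $L=\lceil\log n/\log\log n\rceil$ and $\rho_i=\min(1,(\log n)^i/N)$, so that $\rho_L=1$. For $i=1,\ldots,L$, do the following in $J_{i-1}$.
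\begin{enumerate}
\item Sample a set $Z$ of pivots at rate $\rho_i$, and give each vertex $v$ the label $(A(v)\cap Z,\,D(v)\cap Z)$.
\item Add a shortcut for each related pair that includes a pivot.
\item Form $J_i$ by deleting the pivots and all edges whose ends have different labels.
\end{enumerate}
Along a path the first part of the label grows and the second shrinks, so label classes are convex. Each pivot is alone in its class. Hence $J_i$ is a cell graph.

W.h.p.\ $J_i$ is $O(\log n/\rho_i)$-thin. To see this, list the ancestors of $v$ in $J_{i-1}$ in topological order. If there are more than $c\log n/\rho_i$, then w.h.p.\ one of the last $c\log n/\rho_i$ is a pivot. Every ancestor of $v$ in $J_i$ is a descendant of that pivot, and so comes after it. Descendants are symmetric. Since $\rho_{i+1}/\rho_i\le\log n$, all labels have size $O(\log^2n)$ w.h.p., and Lemma~\ref{lem:list}(i) computes them.

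For each $i\ge0$, apply Lemma~\ref{lem:list}(ii) to $J_i$ in both directions with parameter $M/2$. Let $H_i$ be the subgraph of $J_i$ induced by the intersection of the two sets. It is an $M$-thin cell graph.

\emph{Counting moves.} The \emph{weight} of a path in $J_i$ is the number of vertices related in $J_i$ to some vertex of the path. Fix a path $\Pi$ of weight $w$ in $J_{i-1}$, and write $\rho=\rho_i$. A vertex related to $\Pi$ is a \emph{bridge} if it both reaches $\Pi$ and is reachable from $\Pi$. Otherwise it is a \emph{pure} ancestor or descendant.

If some bridge is a pivot, two shortcuts replace $\Pi$, and we say that $\Pi$ has no pieces. Otherwise $\Pi$ breaks into \emph{pieces}, its maximal subpaths in $J_i$. Each related pivot changes the label at most once along $\Pi$, so the expected number of pieces is at most $1+\rho w$.

Different pieces have different labels, so each vertex contributes to the weight of at most one piece. We claim that the expected number of contributing vertices is at most $5/\rho$. If there are $j$ bridges, they contribute at most $j(1-\rho)^j\le1/\rho$.

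For a pure ancestor $u$, let $f(u)$ be the first vertex of $\Pi$ that it reaches. By convexity, $u$ contributes only if $u$ and $f(u)$ get the same label. Say that $z$ \emph{separates} $u$ if making $z$ a pivot forces these labels to differ. Among any two pure ancestors $u,z$, one separates the other. Indeed, suppose that $f(z)$ is no later than $f(u)$, so $z\leadsto f(u)$. If $z\not\leadsto u$, then $z$ separates $u$. If $z\leadsto u$, then $u$ separates $z$, because $f(z)\not\leadsto u$.

Consequently, when the pure ancestors are sorted by increasing number of separators, the $j$th has at least $(j-1)/2$. Their expected contribution is at most $\sum_{j\ge1}(1-\rho)^{\lceil (j-1)/2\rceil}\le2/\rho$. Pure descendants are symmetric, and the claim follows. By Cauchy--Schwarz, the weights $w_1,w_2,\ldots$ of the pieces satisfy
\begin{equation}\label{eq:sqrt}
\EE\sum_j\sqrt{w_j}\le\sqrt{(1+\rho w)\min(w,5/\rho)}\le\sqrt{6w}.
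\end{equation}

Now take a path in $J_0$. Its weight is at most $16N$. A piece of weight at most $M/2$ in $J_i$ lies in $H_i$ and costs one move. We follow only the heavier pieces to the next level, and none remains at level $L$. By \eqref{eq:sqrt}, the expected total number of heavier pieces is $O(6^{L/2}\sqrt{N/M})=gn^{o(1)}$. By the bound on label sizes, each of them has $O(\log^2n)$ pieces of its own w.h.p. So with probability at least $1/2$ the path can be traversed in $gn^{o(1)}$ moves.

Take the union of $O(\log n)$ independent runs of Phase~2. A union bound over one path for each related pair of $J_0$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:a}
For every $g\ge1$, we have $P(\sigma,N,k)\lesssim Q(\sigma,N/g^2,gk)+gk$.
\end{lemma}

\begin{proof}
We may assume $N\ge1$. Let $M=N/g^2$ and let $\beta=gn^{o(1)}$ be the bound of Lemma~\ref{lem:scaffold}.

Suppose first that we have an $(M,2\beta+1)$-scaffold. Open a thin session on each $H_i$, and maintain a growing set $R$ of reached vertices. On a query, add the sources to $R$ and repeat the following $2\beta+1$ times: extend $R$ along edges with one pass, along shortcuts in memory, and inside each $H_i$ with one query. By \eqref{eq:restart}, $k$ queries cost $\lesssim Q(\sigma,M,gk)+gk$ passes.

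The scaffold also supports a search in any cell graph $J$ of $H$ in $\lesssim Q(\sigma,M,g)+g$ passes. By convexity, a sequence of moves between two vertices of a cell stays in that cell. So we keep the shortcuts inside cells of $J$ and replace $H_i$ by $H_i\cap J$. For ancestor searches we reverse everything.

It remains to build a scaffold. Cut the topological order into intervals of length $2^j$, and let $H^{(j)}$ be the cell graph with these cells. The graph $H^{(0)}$ has no edges. An $(M,\beta)$-scaffold of $H^{(j)}$ is an $(M,2\beta+1)$-scaffold of $H^{(j+1)}$. It therefore supports the searches with which Lemma~\ref{lem:scaffold} builds a fresh $(M,\beta)$-scaffold of $H^{(j+1)}$. After $O(\log n)$ such steps we have a scaffold of $H$.
\end{proof}

\subsection{Trading Space for Lightness}

\begin{lemma}\label{lem:b}
$\displaystyle Q(\sigma,N,k)\lesssim P(1,N,1)+k+\max_{1\le e\le k}\ e\cdot P(\sigma e,\,N/\sigma,\,k/e)$.
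\end{lemma}

\begin{proof}
Let $H$ be the given $N$-thin graph, which we may assume is nonempty. Put $M=N/(2\sigma)$.

\emph{Preprocessing.} Sample a set $Z$ at rate $\min(1,c\log n/M)$. W.h.p.\ each vertex is related to $O(\sigma\log n)$ elements of $Z$. By Lemma~\ref{lem:list}(i), we can compute and store all the sets $A(v)\cap Z$ and $D(v)\cap Z$ with $\tO(n)$ space and $O(\sigma\log^2n)$ non-adaptive searches. A batch of $\lfloor\sigma\rfloor$ searches is a single search in $\lfloor\sigma\rfloor$ disjoint copies of $H$. So preprocessing takes $O(\log^2n)\cdot P(1,N,1)$ passes.

\emph{Two approximations.} Fix the queries, and let $R_i=D(S_i)$. Without a pass, the stored lists give $Z_i=Z\cap R_i$, and then the sets
\[
C_i=\{v:A(v)\cap Z_i\ne\emptyset\},\qquad W_i=\{v:D(v)\cap Z\subseteq Z_i\}.
\]
These sets are down-closed, they grow with $i$, and $C_i\subseteq R_i\subseteq W_i$.

We claim that w.h.p.\ every $H[W_i\setminus C_i]$ is $(N/\sigma)$-light. The sets $R_i$ do not depend on $Z$. So w.h.p.\ $Z$ meets every set $A(v)\cap R_i$ or $D(v)\setminus R_i$ that has more than $M$ elements. Then every $v\in W_i\setminus C_i$ satisfies
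\[
|A(v)\cap R_i|\le M\qquad\text{and}\qquad|D(v)\setminus R_i|\le M .
\]
Let $H'$ be a subgraph with vertex set $U\subseteq W_i\setminus C_i$. Since $R_i$ is down-closed, counting each related pair from its other end gives
\[
\sum_{v\in U\cap R_i}|D_{H'}(v)|\le M|U\cap R_i|,\qquad
\sum_{v\in U\setminus R_i}|A_{H'}(v)|\le M|U\setminus R_i|.
\]
Thus $\min(|A_{H'}(v)|,|D_{H'}(v)|)$ has average at most $M$ over $U$. Markov's inequality proves the claim.

\emph{Answering a query.} We keep $W_i$ as a list, appending $W_i\setminus W_{i-1}$ in reverse topological order at query $i$ (with $W_0=\emptyset$). Each $W_i$ is down-closed, so every edge out of a listed vertex goes to an earlier one. Split the list into consecutive \emph{blocks} whose sizes are the powers of two in the binary expansion of $|W_i|$, largest first.

Each block $B$ has its own session. If that session was opened at query $j$, it runs on $H[B\setminus C_j]$. This graph is $(N/\sigma)$-light because $B\subseteq W_j$.

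To answer query $i$, process the blocks from last to first. For a block $B$, let $S_{i,B}$ consist of its vertices that lie in $S_i$ or have an in-neighbor in $R_i\setminus B$. Such in-neighbors lie in blocks already processed, so one pass finds $S_{i,B}$. Since $C_j$ is a down-closed subset of $R_i$,
\[
R_i\cap B=(B\cap C_j)\cup D_{H[B\setminus C_j]}(S_{i,B}\setminus C_j).
\]
The sets $S_{i,B}$ grow with $i$, so one query to the session of $B$ gives $R_i\cap B$.

\emph{Counting passes.} Fix a block size $m$, and put $e=\min(k,n/(\sigma m))$. We close the session of a block of size $m$ when the block disappears or after $\lfloor k/e\rfloor$ queries, and open a new one when needed. Each of these is a $(\sigma e,N/\sigma,k/e)$-session.

At each query there is at most one block of size $m$. If $e=k$, we therefore open at most $e$ such sessions. Otherwise at most $n/(\sigma m)=e$ different blocks of size $m$ ever occur, each during an interval of queries. There are also at most $k/\lfloor k/e\rfloor\le2e$ restarts. So we open at most $3e$ sessions for each of the $O(\log n)$ sizes. Finding the sets $S_{i,B}$ takes $O(k\log n)$ further passes, and only $O(\log n)$ sessions are open at any time.
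\end{proof}

\subsection{Solving the Recurrences}

\begin{proof}[Proof of Proposition~\ref{prop:ordered}]
We may assume $\alpha_0\le1/2$. Call $\alpha$ \emph{achievable} if $P(1,N,1)\lesssim N^\alpha$ for all $N$. For $N\ge 1$, Lemma~\ref{lem:a} with $g=2\sqrt N$ calls only sessions on empty graphs. So $1/2$ is achievable.

We will find $\eta=\eta(\alpha_0)>0$ such that, whenever $\alpha\in[\alpha_0,1/2]$ is achievable, so is $(1-\eta)\alpha$. A constant number of applications then shows that $\alpha_0$ is achievable. This suffices because every $n$-node DAG is $n$-light.

Put $\xi=\alpha_0-(1-2\alpha_0)^2/(8\alpha_0)$. The hypothesis $\alpha_0>(\sqrt2-1)/2$ gives $\xi>0$. Also $\xi\le\alpha\le1/2$, and for all real $\theta$,
\begin{equation}\label{eq:quad}
2\alpha\theta^2-(1-2\alpha)\theta+\alpha\ \ge\ \alpha-\frac{(1-2\alpha)^2}{8\alpha}\ \ge\ \xi .
\end{equation}
We show by induction on $\theta=0,\xi,2\xi,\ldots$ that there is a constant $C\ge\theta$, depending only on $\theta$ and $\alpha_0$, with
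\begin{equation}\label{eq:hyp}
Q(\sigma,N,\sigma^\theta)\lesssim N^\alpha+\sigma^C\qquad\text{for all }\sigma,N.
\end{equation}
For $\theta=0$ this holds because $\alpha$ is achievable.

First note that \eqref{eq:hyp} implies, for every $k\ge1$,
\begin{equation}\label{eq:allk}
P(\sigma,N,k)\lesssim N^\alpha(y+y^{2\alpha})+k\sigma^C,\qquad\text{where }y=k/\sigma^\theta .
\end{equation}
For $y\le1$, use Lemma~\ref{lem:a} with $g=1/y$. For $y>1$, use the case $y=1$ and \eqref{eq:restart}.

Now apply Lemma~\ref{lem:b} with $k=\sigma^{\theta+\xi}$. For $1\le e\le k$, use \eqref{eq:allk} with $y=\sigma^\xi e^{-1-\theta}$ to get
\[
e\cdot P(\sigma e,N/\sigma,k/e)\lesssim
N^\alpha\Bigl(\sigma^{\xi-\alpha}e^{-\theta}+\sigma^{2\alpha\xi-\alpha}e^{1-2\alpha-2\alpha\theta}\Bigr)+k(\sigma k)^C .
\]
The first term in parentheses is at most $1$. The second is monotone in $e$, so we check the endpoints. At $e=1$ it is at most $1$, since $\xi\le1/2$. At $e=k$ it is $\sigma$ raised to the power
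\[
\xi(1-2\alpha\theta)-\bigl(2\alpha\theta^2-(1-2\alpha)\theta+\alpha\bigr),
\]
which is at most $0$ by \eqref{eq:quad}. This proves \eqref{eq:hyp} for $\theta+\xi$, with the constant $\theta+\xi+C(1+\theta+\xi)$.

After $\lceil5/\xi\rceil$ steps we have $\theta\ge5$, so $\theta\ge2\alpha\theta\ge2$. Then \eqref{eq:window} and \eqref{eq:allk} give
\[
P(1,N,1)\lesssim\sigma\,(N^\alpha\sigma^{-2}+\sigma^C).
\]
For $N\ge1$, choose $\sigma=N^{\alpha/(C+2)}$. This shows that $(1-\eta)\alpha$ is achievable with $\eta=1/(C+2)$.
\end{proof}

\subsection{Topological Sorting and SCC Decomposition}

The decomposition below adapts those of \cite{BNW,ABC}, with the random-order analysis of \cite{CKR}.

\begin{lemma}\label{lem:general}
If \msr on ordered DAGs can be solved w.h.p.\ in $p$ semi-streaming passes, then \scctopo on general digraphs can be solved w.h.p.\ in $p\cdot\polylog n$ semi-streaming passes.
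\end{lemma}

\begin{proof}
We maintain an ordered partition of the vertices into \emph{groups}, each contained in one SCC. Initially the groups are singletons in any order. Let $G'$ be the graph with the groups contracted and loops removed. Give its forward edges length $0$ and its backward edges length $1$. The forward edges form an ordered DAG.

Let $B^+(S,r)$ and $B^-(S,r)$ be the out-ball and in-ball of radius $r$ around $S$. Each takes $r+1$ searches along forward edges and $r$ more passes. At the same cost we can compute one ball in each of any family of disjoint induced subgraphs.

Let $\Delta=\lceil c\log^2n\rceil$ for a large constant $c$. In one \emph{round}, we refine an ordered partition of $V(G')$, starting from a single part. At each level, all unfinished parts $X$ with $m=|X|\ge2$ are split in parallel, using distances in $G'[X]$. From the balls of $O(\log n)$ random vertices of $X$, estimate all sizes $|B^\pm(v,\Delta)|$ to within $m/8$. Call a ball \emph{large} if its estimate exceeds $5m/8$, and \emph{small} otherwise. Large balls have more than $m/2$ vertices and small ones have at most $3m/4$.
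\begin{enumerate}
\item Suppose that both balls of some vertex $z$ are large. Choose $r$ uniformly from $\{\Delta+1,\ldots,2\Delta\}$, and put $B^\pm=B^\pm(z,r)$. Replace $X$ by
\[
B^-\setminus B^+,\qquad X\setminus(B^-\cup B^+),\qquad B^-\cap B^+,\qquad B^+\setminus B^-,
\]
in this order. The third part lies in one SCC and is declared finished. The others have fewer than $m/2$ vertices.
\item Otherwise, at least half of the vertices have small out-balls, or at least half have small in-balls. Assume the former; the latter is symmetric. Put these \emph{centers} in random order, and choose $r$ uniformly from $\{1,\ldots,\Delta\}$. By binary search, find the shortest prefix $S$ with $|B^+(S,r)|\ge m/8$. Replace $X$ by $X\setminus B^+(S,r)$ followed by $B^+(S,r)$. Both parts have at most $7m/8$ vertices.
\end{enumerate}
After $O(\log n)$ levels, every part is finished or a singleton. These parts, in order, become the new groups.

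An edge $(u,v)$ is backward in the new order only if, at some split, it left the chosen out-ball or entered the chosen in-ball. An edge of length $0$ never does so. In the first case, an edge of length $1$ does so with probability at most $2/\Delta$.

In the second case, the edge can leave the ball only if the first center within distance $r$ of $u$ is at distance exactly $r$. Let $n_r$ count the centers whose out-ball of radius $r$ contains $u$. The probability is then at most
\[
\frac1\Delta\sum_{r:\,n_r>0}\frac{n_r-n_{r-1}}{n_r}\le\frac{1+\ln n}{\Delta}.
\]
So a round creates no backward edges, and each existing one survives with probability at most $1/2$. After $O(\log n)$ rounds none is left w.h.p. Then $G'$ is acyclic, so the groups are exactly the SCCs, in topological order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Proposition~\ref{prop:ordered} and Lemma~\ref{lem:general} solve \scctopo. Its output also answers \topo, \scc, \acyc, and \sconn. For \msr, contract the SCCs and apply Proposition~\ref{prop:ordered} once more.
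\end{proof}

\section{A Polynomial Pass Lower Bound}\label{sec:lb}

\subsection{A Query Problem That Needs Many Rounds}

Let $I$ be an index set of size $K\ge2$. We define a partial Boolean function $f_h$ on $\ell=(K+K^2)^h$ bits. An instance of height $0$ is one bit. It is always \emph{valid}, and its value is that bit.

An instance of height $h\ge1$ consists of instances of height $h-1$: a \emph{selector} $E_a$ for each $a\in I$, and a \emph{data instance} $X_{a,j}$ for each $a,j\in I$. It is valid if all of these are valid and exactly one selector $E_a$ has value $1$. We call this $a$ the \emph{selected index}. The value is then
\[
f_h=\bigvee_{j\in I}f_{h-1}(X_{a,j}).
\]

We define a distribution $\mu_h$ on pairs $(z,\kappa)$. Here $z$ is a valid input of value $0$, and the \emph{key} $\kappa$ is a position whose flip gives a valid input of value $1$. For $h=0$, take $z=0$. For $h\ge1$, draw independent pairs from $\mu_{h-1}$ for all subinstances, and let $z^\circ$ be the resulting input. Then draw $a,j\in I$ independently and uniformly. Obtain $z$ from $z^\circ$ by flipping the key of $E_a$, and let $\kappa$ be the key of $X_{a,j}$.

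Fix $0<\gamma\le1$ and put
\[
\Lambda=\frac K{16}\,\bigl(2-K^{-\gamma}\bigr)^{1/\gamma}.
\]

\begin{lemma}\label{lem:query}
Run a randomized parallel decision tree on $z$, where $(z,\kappa)\sim\mu_h$. Suppose that it makes $q_i$ queries in expectation in round $i$, and queries $\kappa$ with probability $\pi$. Then $\sum_iq_i^\gamma\ge(\pi\Lambda^h)^\gamma$.
\end{lemma}

\begin{proof}
For $h=0$ we have $\pi^\gamma\le(\sum_iq_i)^\gamma\le\sum_iq_i^\gamma$. Now let $h\ge1$ and $\pi>0$.

Consider also the run on $z^\circ$ with the same coins. Let $Y_i$ be its number of queries in round $i$. For $c\in I$, let $i_c$ be the first round in which it queries the key of $E_c$, or $\infty$ if there is none. The runs on $z$ and $z^\circ$ make the same queries up to and including round $i_a$. Hence, for a uniform index $c$ independent of the subinstances, their keys, and the coins,
\begin{equation}\label{eq:decoy}
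\EE\bigl[Y_i\cdot\mathbf 1(i\le i_c)\bigr]\le q_i .
\end{equation}
Let $i^*$ be the first round with $\Pr[i_a\le i^*]\ge\pi/4$, or $\infty$ if there is none. Note that $i^*$ is not random. Put
\[
U=\sum_{i\le i^*}q_i^\gamma,\qquad U'=\sum_{i>i^*}q_i^\gamma,\qquad\zeta=\bigl(\pi K\Lambda^{h-1}/16\bigr)^\gamma .
\]

\emph{The data bound: $K^{-\gamma}U+U'\ge\zeta$.} We build a tree for $\mu_{h-1}$. It draws $a,j,c$ independently and uniformly, places its input at $X_{a,j}$, and samples all other subinstances together with their keys. It simulates the given tree on $z$. If the key of $E_a$ or $E_c$ is queried in a round before $i^*$, it stops after that round. This has probability at most $\pi/2$, so the new tree queries its key with probability at least $\pi/2$.

If a round $i\le i^*$ is executed, then $i\le\min(i_a,i_c)$. Its queries are therefore those of the run on $z^\circ$. That run and $i_c$ are jointly independent of $(a,j)$. By \eqref{eq:decoy}, the expected number of queries to $X_{a,j}$ in round $i$ is at most $q_i/K^2$. For $i>i^*$ it is at most $q_i/K$, because $z$ is independent of $j$. Induction gives $K^{-2\gamma}U+K^{-\gamma}U'\ge(\pi\Lambda^{h-1}/2)^\gamma$, which implies the bound.

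\emph{The selector bound: $U\ge\zeta$.} If $i^*=\infty$, then $U'=0$ and the data bound suffices. Otherwise we build another tree for $\mu_{h-1}$. It draws a uniform pair of distinct indices $a,c$, places its input at $E_a$, and samples the rest. It simulates the run on $z^\circ$ through round $\min(i^*,i_c)$. By the symmetry of $a$ and $c$, it queries its key with probability
\[
\Pr[i_a\le\min(i^*,i_c)]\ge\tfrac12\Pr[\min(i_a,i_c)\le i^*]\ge\pi/8 .
\]
Given $c$, the run, and the keys, the index $a$ is uniform among $K-1$ values. By \eqref{eq:decoy}, the tree makes at most $q_i/(K-1)\le2q_i/K$ queries in expectation in round $i\le i^*$. Induction gives the bound.

Combining the two bounds,
\[
U+U'=(K^{-\gamma}U+U')+(1-K^{-\gamma})U\ge(2-K^{-\gamma})\zeta=(\pi\Lambda^h)^\gamma.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:query}
If a randomized parallel decision tree with $r$ rounds and $q$ queries computes $f_h$ with error at most $2/5$ on every valid input, then $q\,r^{1/\gamma}\ge\Lambda^h/5$.
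\end{corollary}

\begin{proof}
Flipping $\kappa$ changes the acceptance probability by at least $1/5$, and it changes a run only if $\kappa$ is queried. So $\pi\ge1/5$. Also $\sum_iq_i^\gamma\le rq^\gamma$.
\end{proof}

\subsection{A Graph for the Query Problem}

Let $b=\lceil c_0\log\ell\rceil$ for the full instance. This value stays fixed throughout the recursion. For each input position, Alice holds a string $x\in\{0,1\}^b$ and Bob holds a string $y\in\{0,1\}^b$. The bit at that position is $\IP(x,y)$. We define a DAG $\Gamma_h$ with one source and one sink. Each edge belongs to a player, whose strings determine whether it is \emph{present}.

The graph $\Gamma_0$ has layers $0,\ldots,2b$ and tracks the partial inner product. Even layers have vertices $u\in\{0,1\}$, except that the first has only the source $0$ and the last has only the sink $1$. Odd layers have vertices $(u,w)\in\{0,1\}^2$. Alice's edge $u\to(u,w)$ into layer $2i-1$ is present if $w=x_i$. Bob's edge $(u,w)\to u'$ into layer $2i$ is present if $u'=u\oplus wy_i$. There is a present source--sink path exactly when $\IP(x,y)=1$.

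For $h\ge1$, the graph $\Gamma_h$ has a new source $s$, a new sink $t$, and the following copies of $\Gamma_{h-1}$. For each $a$ there are two copies, \emph{entrance $a$} and \emph{exit $a$}, both reading the strings of $E_a$. For each $a,j$ there is one copy reading the strings of $X_{a,j}$, which we also call $X_{a,j}$. Let $s_a$ be the sink of entrance $a$, and let $t_a$ be the source of exit $a$. For all $a,j$, we add the \emph{connectors}
\[
s\to\text{source of entrance }a,\quad s_a\to\text{source of }X_{a,j},\quad\text{sink of }X_{a,j}\to t_a,\quad\text{sink of exit }a\to t .
\]
They belong to Alice and are always present. By induction, a valid input of value $1$ gives a present $s$--$t$ path.

Fix a valid input. We call the whole graph an \emph{active} copy. In an active copy with selected index $a$, all entrances, all exits, and the copies $X_{a,j}$ are active. The copies $X_{c,j}$ with $c\ne a$ are \emph{idle}. A vertex is active if it lies in no idle copy, and an edge is idle if it lies inside an idle copy. Every edge is idle, or joins two active vertices, or is a connector that attaches an idle copy $X_{c,j}$ to the active vertex $s_c$ or $t_c$.

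\begin{lemma}\label{lem:mark}
For a valid input of value $0$, we can mark a set of active vertices so that:
\begin{enumerate}
\item[(i)] $s$ is marked and $t$ is not;
\item[(ii)] no present edge goes from a marked vertex to an unmarked active vertex;
\item[(iii)] for every unselected index $c$ of every active copy, $s_c$ is unmarked and $t_c$ is marked.
\end{enumerate}
\end{lemma}

\begin{proof}
We show by induction that any marking of the two terminals of an active copy extends to satisfy (ii) and (iii), unless the copy has value $1$, a marked source, and an unmarked sink. At height $0$, mark everything reachable by present edges from a marked terminal.

At larger height, let $a$ be the selected index. Give the status of the source to the sources of all entrances, to $s_a$, and to the sources of all $X_{a,j}$. Give the status of the sink to the sinks of all $X_{a,j}$, to $t_a$, and to the sinks of all exits. Set the other $s_c,t_c$ according to (iii). Every connector between active vertices now joins vertices of equal status.

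The induction hypothesis applies to each active subcopy. The unselected entrances and exits have value $0$. The selected ones have terminals of equal status. Each $X_{a,j}$ inherits the statuses of the parent's terminals and has value at most that of the parent.
\end{proof}

\subsection{Drawing the Graph in a Small Lattice}

The graph $\Gamma_h$ has more than $K^{2h}$ vertices, which is too many. We now identify most of them without changing the answer.

Let $d,\lambda\ge2$ be integers, and take $I=\{0,\ldots,\lambda-1\}^d$. Thus $K=\lambda^d$, and every $a\in I$ has Euclidean norm $|a|\le\rho:=\lambda d$. Put
\[
T_h=2b\cdot7^h,\qquad L_h=2(22\rho)^h .
\]
A point $(\tau,x,\phi)\in\ZZ\times\ZZ^d\times\ZZ$ has \emph{time} $\tau$, \emph{position} $x$, and \emph{phase} $\phi$. Call a function $u(\tau,x)$ \emph{$L$-regular} if it is $1$-Lipschitz for the metric $L^2|\tau-\tau'|+L|x-x'|$.

\begin{lemma}\label{lem:draw}
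There is a map from the vertices of $\Gamma_h$ to $\ZZ\times\ZZ^d\times\ZZ$, independent of the input, with the following properties.
\begin{enumerate}
\item[(a)] The source maps to $(0,0,0)$ and the sink to $(T_h,0,0)$. The displacement $(\theta,\xi,\eta)$ of every edge satisfies $\theta>0$, $|\xi|\le L_h\theta$, and $|\eta|\le L_h^2\theta$.
\item[(b)] For every valid input, distinct active vertices get distinct pairs $(\tau,x)$.
\item[(c)] For every valid input, there is an $L_h$-regular $u:\RR\times\RR^d\to\RR$ such that $\psi(\tau,x,\phi)=\phi-u(\tau,x)$ is zero at every active vertex and strictly increases along every idle edge.
\end{enumerate}
\end{lemma}

\begin{proof}
For $h=0$, put layer $\tau$ at time $\tau$ and phase $0$. Give its vertices distinct positions in $\{0,1\}^2\times\{0\}^{d-2}$, with both terminals at position $0$. Take $u=0$.

For $h\ge1$, write $T=T_{h-1}$ and $L=L_{h-1}$. Counting absent edges too, every vertex lies on a source--sink path. So (a) confines the drawing of $\Gamma_{h-1}$ to
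\begin{equation}\label{eq:box}
0\le\tau\le T,\qquad|x|\le LT,\qquad|\phi|\le L^2T .
\end{equation}

\emph{The map.} Define offsets $p_j=6LTj$ and velocities $v_a=4La$. Put $s$ at $(0,0,0)$ and $t$ at $(7T,0,0)$. A vertex drawn at $(\tau,x,\phi)$ in $\Gamma_{h-1}$ is placed at
\[
\begin{array}{ll}
(T+\tau,\ \ x+p_a,\ \ \phi)&\text{in entrance }a,\\[2pt]
(3T+\tau,\ \ x+p_j+\tau v_a,\ \ \phi+2\langle v_a,x+p_j\rangle+\tau|v_a|^2)&\text{in }X_{a,j},\\[2pt]
(5T+\tau,\ \ x+p_a,\ \ \phi)&\text{in exit }a.
\end{array}
\]

\emph{Property (a).} We have $|x+p_j|\le7\rho LT$ and $|v_a|\le4\rho L$. Hence all new positions have norm at most $11\rho LT$, and all new phases have absolute value at most $73\rho^2L^2T$. Each connector lasts for time $T$, so it satisfies (a) with $L_h=22\rho L$. Edges in entrances and exits keep their displacements. In $X_{a,j}$, a displacement $(\theta,\xi,\eta)$ becomes
\begin{equation}\label{eq:boost}
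\bigl(\theta,\ \ \xi+\theta v_a,\ \ \eta+2\langle v_a,\xi\rangle+\theta|v_a|^2\bigr).
\end{equation}
Its last two entries have norm at most $5\rho L\theta$ and $25\rho^2L^2\theta$, as required.

\emph{Property (b).} The three kinds of copies and the two terminals occupy disjoint time intervals. The active data copies all have the same velocity. At any fixed time, the active copies therefore lie in balls of radius $LT$ whose centers are at least $6LT$ apart. Induction gives (b).

\emph{Gluing.} Let $\Omega=[0,T]\times\{x:|x|\le LT\}$. Suppose that $u_j$, $j\in I$, are functions supplied by (c) at height $h-1$. Each vanishes at the origin, since the source is active. So $|u_j|\le2L^2T$ on $\Omega$. Define
\[
\tilde u(\tau,x+p_j)=u_j(\tau,x)\qquad\text{for }(\tau,x)\in\Omega .
\]
Points in different translates of $\Omega$ have positions at least $4LT$ apart, and their values differ by at most $4L^2T$. Thus $\tilde u$ is $L$-regular. By Fact~\ref{fact:ext} it has an $L$-regular extension to $\RR\times\RR^d$, and $\tilde u(0,0)=0$.

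\emph{The function $u$.} Let $a$ be the selected index. Glue the functions of the selectors into $u_E$, and those of the instances $X_{a,j}$, $j\in I$, into $u_X$. For $0\le\tau\le T$ and $|x|\le11\rho LT$, set
\begin{align*}
u(0,x)=u(7T,x)&=0,\\
u(T+\tau,x)=u(5T+\tau,x)&=u_E(\tau,x),\\
u(3T+\tau,x)&=2\langle v_a,x\rangle-\tau|v_a|^2+u_X(\tau,x-\tau v_a).
\end{align*}
Within each of these five time intervals, $u$ changes by at most $21\rho^2L^2|\tau-\tau'|+9\rho L|x-x'|$. Throughout them, $|u|\le120\rho^2L^2T$. Different intervals are at least $T$ apart, and $L_h^2=484\rho^2L^2$. So $u$ is $L_h$-regular, and we extend it by Fact~\ref{fact:ext}.

\emph{Property (c).} Clearly $\psi=0$ at $s$ and $t$. On each entrance and exit, $\psi$ equals the function $\psi$ of that subinstance. The same is true on $X_{a,j}$, because at the image of $(\tau,x,\phi)$ the value of $u$ is $2\langle v_a,x+p_j\rangle+\tau|v_a|^2+u_j(\tau,x)$. By induction, $\psi$ vanishes at all active vertices and increases along all idle edges inside these subcopies.

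It remains to consider an edge of $X_{c,j}$ with $c\ne a$. Let $(\theta,\xi,\eta)$ be its displacement in $\Gamma_{h-1}$. Put $w=v_c-v_a$, so that $|w|\ge4L$. Along the edge, the argument of $u_X$ moves by $(\theta,\xi+\theta w)$. Hence $u_X$ changes by at most $\theta(2L^2+L|w|)$. By \eqref{eq:boost} with $c$ in place of $a$, the increase in $\psi$ is at least
\[
\eta+2\langle w,\xi\rangle+\theta|w|^2-\theta(2L^2+L|w|)\ \ge\ \theta\bigl(|w|^2-3L|w|-3L^2\bigr)\ \ge\ \theta L^2>0.\qedhere
\]
\end{proof}

Let $G$ be the graph whose vertices are the lattice points used by the drawing, and whose edges are the images of the present edges. It is a DAG, since time increases along edges. We keep the names $s,t$ for the images of the terminals. By \eqref{eq:box} at height $h$, its number of vertices is
\begin{equation}\label{eq:size}
n_h\le(3L_hT_h)^{d+2}=\bigl(12b\,(154\lambda d)^h\bigr)^{d+2}.
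\end{equation}

\begin{lemma}\label{lem:sound}
For every valid input $z$, we have $s\leadsto t$ in $G$ if and only if $f_h(z)=1$.
\end{lemma}

\begin{proof}
If $f_h(z)=1$, a present $s$--$t$ path of $\Gamma_h$ maps to a path of $G$.

Suppose that $f_h(z)=0$. Let $R$ consist of the points with $\psi>0$, together with the images of the vertices marked in Lemma~\ref{lem:mark}. Then $\psi\ge0$ on $R$. By Lemma~\ref{lem:draw}(b,c), the image of an active vertex is in $R$ exactly when that vertex is marked. In particular, $s\in R$ and $t\notin R$.

No edge of $G$ leaves $R$. For an edge between active vertices, this is Lemma~\ref{lem:mark}(ii). An idle edge that starts in $R$ ends at a point with $\psi>0$. Every other edge starts at an unmarked $s_c$ or ends at a marked $t_c$.
\end{proof}

\subsection{From Queries to Passes}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose
\[
d=\lceil16/\eps\rceil,\qquad\lambda=(200d)^{d+2},\qquad\gamma=\frac1{d\ln K}.
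\]
Since $b=O_\eps(h)$, the bound \eqref{eq:size} gives $n_h\le\lambda^{(d+3)h}$ for all large $h$.

The function $\ln(2-\exp(-x))$ has value $0$ and derivative $1$ at $x=0$, and its second derivative is at least $-2$ for $x\ge0$. So it is at least $x-x^2$. Taking $x=1/d$ gives
\[
\Lambda\ge K^{2-1/d}/16\ge\lambda^{2d-2}.
\]
Given $n$, take the largest $h$ with $\lambda^{(d+3)h}\le n$, and pad $G$ with isolated vertices. Then
\[
\Lambda^h=\Omega_\eps\bigl(n^{2-8/(d+3)}\bigr)=\Omega_\eps\bigl(n^{2-\eps/2}\bigr).
\]

Consider a $p$-pass algorithm for \reach with $S\le n^{2-\eps}$ bits of space. The drawing does not depend on the input, so each player can list their own edges of $G$ without repetition. Alice's edges start at even times and Bob's at odd times, so no edge appears twice in the combined stream. The players simulate the algorithm by exchanging its memory, and the last message contains the answer. This takes $2p$ rounds and $O(pS)$ bits. By Lemma~\ref{lem:sound}, the answer equals $f_h(z)$ with probability at least $2/3$ whenever the vector $z$ of inner products is valid.

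For large $n$, Fact~\ref{fact:lift} gives a parallel decision tree for $f_h$ with $2p$ rounds, $O(pS)$ queries, and error at most $2/5$. By Corollary~\ref{cor:query},
\[
S\cdot p^{1+1/\gamma}=\Omega_\eps(n^{2-\eps/2}).
\]
Since $1+1/\gamma<2/\gamma$, we get $p\ge n^{\eps\gamma/4}$ for all large $n$. Finally, $1/\gamma=d^2(d+2)\ln(200d)$, so $\delta=\eps\gamma/4=\Omega(\eps^4/\log(2/\eps))$.
\end{proof}

\section{Pass Complexity of Related Problems and Consequences}\label{sec:cons}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
We apply standard reductions \cite{GO,CGMV,GJ} to the graph $G$ of Section~\ref{sec:lb}.

For \acyc and \scc, add the edge $(t,s)$. This creates a cycle, and puts $s$ and $t$ in one SCC, exactly when $s\leadsto t$. For \topo, run the sorting algorithm on this new graph, stopping it if it exceeds its resource bounds. One more pass checks whether it returned a topological order, which decides \acyc. For \sconn, add edges from $t$ to all other vertices and from all other vertices to $s$. The result is strongly connected exactly when $s\leadsto t$.

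For distances, regard the times used by the drawing as layers. By induction, every edge joins two consecutive layers. So $s\leadsto t$ exactly when the undirected $s,t$-distance is the number of layers minus one.

For matching, take a left copy of each vertex except $t$ and a right copy of each vertex except $s$. Join the two copies of every vertex other than $s,t$. For each edge $(u,v)$, join the left copy of $u$ to the right copy of $v$. Edges of the first kind form a matching that misses only $s$ and $t$. It has an augmenting path exactly when $s\leadsto t$.

Each reduction at most doubles the number of vertices, and adds at most one pass and $O(n\log n)$ bits. Applying the lower bound with $\eps/2$ absorbs these losses.
\end{proof}

Thus \reach, \topo, \acyc, \sconn, and \scc each need between $n^{\delta_0}$ and $O(n^{0.208})$ semi-streaming passes, for an absolute constant $\delta_0>0$. We have not determined the exponent. The value of $\delta_0$ from our proof is very small, and we do not claim that $(\sqrt2-1)/2$ is optimal. Our algorithm also does not compute distances, for which the $n^{1/3+o(1)}$ bound of \cite{HLMT} remains the best we know.

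\section{AI Disclosure Statement}

This paper, including its proofs, was produced by an AI model. The proofs have not been refereed or machine-checked.

\end{document}
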